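# Planar Rigidity and Maximum Sparse Subgraphs in Almost-Linear Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that generic rigidity of an $m$-edge graph in the plane can be decided in randomized $m^{1+o(1)}$ time. The same bound holds for rigid components, global rigidity, and a minimum-cost Laman subgraph. The best previous bound on $n$ vertices was $O(n^2)$, which dates from the 1980s.

These results follow from one reduction to maximum flow. It finds a maximum-weight $(k,\ell)$-sparse subgraph, and it allows hyperedges, capacities, and vertex-dependent $k$. Directed minimum cut is the feasibility problem of a special case. The algorithm raises all edges fractionally at once, and uses random arborescences to locate the sets that would become overfull.

## 1 Introduction

A graph is *rigid in the plane* if a generic framework with bars for edges and joints for vertices cannot flex. By the theorem of Pollaczek-Geiringer and Laman [PG27, Lam70], this holds exactly when the graph has $2n-3$ edges of which no $t\ge2$ vertices span more than $2t-3$. Replacing $2t-3$ by $kt-\ell$ defines the *$(k,\ell)$-sparse* edge sets. They form a matroid for $0\le\ell<2k$ [Lor79].

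Quadratic algorithms for rigidity go back to Imai [Ima85], Gabow–Westermann [GW92], and Hendrickson [Hen92]. The pebble game [JH97, LS08] takes $O(n^2)$ time for all fixed $k,\ell$, and Deák–Madarasi [DM25] match this with weights. Faster algorithms cover two restricted cases:

- For fixed $k$, *recognizing* a sparse graph takes almost-linear time [DM26]. This does not decide rigidity when there are surplus edges.
- For $\ell=k$, that is, for unions of $k$ forests, optimization takes $\mathrm{poly}(k)\,m^{1+o(1)}$ time [AK26, Zho26].

To our knowledge, no subquadratic algorithm for planar rigidity was known.

We give an almost-linear algorithm for a more general problem. Let $H=(V,E)$ be a hypergraph with $m$ edges, no isolated vertices, and size $p=\sum_e|e|$. Every edge has at least two vertices. Each vertex has a *budget* $k_v\ge\kappa\ge1$, each edge has a *capacity* $c_e\ge0$, and $0\le\ell<2\kappa$. These numbers are integers bounded by $\mathrm{poly}(p)$.

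Write $V(F)=\bigcup_{e\in F}e$, and write $k(\cdot),x(\cdot),c(\cdot)$ for sums over sets. A vector $x\in\mathbb R^E_{\ge0}$ is *sparse* if
$$x(F)\le b(F):=k(V(F))-\ell\qquad\text{for all nonempty }F\subseteq E.$$
Put $\gamma=\min\{1,\,2-\ell/\kappa\}$. The notation $\widetilde O$ hides factors polylogarithmic in $p$.

**Theorem 1.1.** *Given real edge weights, a maximum-weight integral sparse vector $x\le c$ can be found with high probability. The algorithm solves maximum-flow instances of total size $\widetilde O(p/\gamma^3)$ and spends $\widetilde O(p/\gamma^3)$ time outside them.*

With the flow algorithm of [vdB+23], the running time is $p^{1+o(1)}/\gamma^3$. This is almost linear for every fixed pair $0\le\ell<2k$. It is also almost linear for unbounded $k$ whenever $\ell\le1.99k$. The case $(k,\ell)=(2,3)$ gives our main application.

**Corollary 1.2.** *In $m^{1+o(1)}$ time, with high probability, one can decide whether a graph is generically rigid in the plane and whether it is generically globally rigid there. One can also find its rigid components, its redundant edges, and a minimum-cost basis of its rigidity matroid.*

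Taking $k_v=\ell=k$ finds the edge set of a maximum-weight union of $k$ forests, with no polynomial dependence on $k$.

Theorem 1.1 also contains the directed minimum cut theorem of Fleischmann, Li, Saranurak, and Wang [FLSW26]. In a rooted digraph, let $k_v$ be the weighted in-degree of each non-root vertex. Turn each arc between non-root vertices into an edge whose capacity is the arc's weight. For $\ell\le\min_vk_v$, all rooted cuts have weight at least $\ell$ exactly when $c$ itself is sparse. Their theorem is thus the feasibility test for $\ell\le\kappa$. We use their sampling lemma, so we do not give an independent proof of it. The range $\ell\ge2\kappa$ is outside our method.

The main tool is a *filter*, which takes a proposed increase of a sparse vector and decides for all edges at once where to allow it. Section 2 states the filter and derives the results above. Section 3 builds it from one sampling subroutine, which Section 4 supplies. Section 5 handles weights and integrality.

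## 2 Sparse Subgraphs via Filtered Increases

**Slack and covers.** The *slack* of a nonempty edge set is $\sigma_x(F)=b(F)-x(F)$. The set is *tight* if its slack is zero. Since $F\mapsto k(V(F))$ is submodular, intersecting sets satisfy
$$\sigma_x(F\cup F')+\sigma_x(F\cap F')\le\sigma_x(F)+\sigma_x(F').\tag{1}$$
A *cover* is a family of disjoint nonempty edge sets $F_1,\dots,F_q$. Its *remainder* is $E\setminus\bigcup_iF_i$. Its *value* is $\sum_ib(F_i)$ plus the capacity of the remainder. The next statement is Edmonds' theorem on intersecting submodular functions, applied to $b$.

**Theorem 2.1** ([Edm70]). *The sparse vectors $x\le c$ form an integral polymatroid. All maximal ones have the same total $x(E)$, called the rank, and it equals the minimum value of a cover. For positive weights, raising the coordinates as far as possible in order of decreasing weight gives an integral optimum.*

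Consequently, a maximal vector is tight on each set of an optimal cover and equals $c$ on the remainder.

**Sufficient goal: an optimal cover.** Section 5 proves the following reduction.

**Lemma 2.2** (Recovery). *A maximum-weight integral sparse vector can be computed from optimal covers of hypergraphs of total size $\widetilde O(p)$, with $\widetilde O(p)$ further time. These hypergraphs have the same $\ell$ and $\kappa$.*

**Previous approach: one edge at a time.** The pebble game inserts an edge after searching for a tight set that contains it. One search may visit the whole graph. For forests, Arkhipov and Kolmogorov [AK26] insert many edges at once through a flow relaxation, at a cost polynomial in $k$.

**Our approach: filtered increases.** We propose the same fractional increase on many edges. We may refuse it on an edge, provided we exhibit a set of small slack containing that edge. Below, all vectors have polynomially bounded entries with a polynomially bounded common denominator. Let $C=1+\lceil4/\gamma\rceil$.

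**Lemma 2.3** (Filter). *Given a sparse $x$ and a vector $y\ge0$, we can compute a list $\mathcal B$ of nonempty edge sets such that:*

- *(a) every $F\in\mathcal B$ has $\sigma_x(F)<C\,y(F)$;*
- *(b) every edge lies in at most $\Lambda=\widetilde O(1/\gamma)$ sets of $\mathcal B$;*
- *(c) with high probability, $x$ stays sparse when $y_e$ is added on every edge $e\notin\bigcup\mathcal B$.*

*The total size of the flow instances and the further time are $\widetilde O(p/\gamma)$.*

Call the edges of $\bigcup\mathcal B$ *blocked*. The filter may block edges unnecessarily, since (a) loses a factor $C$. Applying it at decreasing scales still gives an exactly optimal cover.

*Proof of Theorem 1.1.* By Lemma 2.2, it suffices to compute an optimal cover.

Let $\theta_{\max}$ be the least power of two that is at least $1$ and at least every capacity. Let $\theta_{\min}$ be the largest power of two below $1/(C\Lambda m^2)$. There are $h=O(\log p)$ powers of two from $\theta_{\min}$ to $\theta_{\max}$.

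Start with $x=0$ and no *recorded* sets. An edge is *saturated* if $x_e=c_e$. It is *settled* if it is saturated or lies in a recorded set. Repeat the following pass until all edges are settled.

> **Algorithm 1: One pass**
>
> 1. Let $S$ be the set of unsettled edges, and let $a=|S|$.
> 2. For $\theta=\theta_{\max},\theta_{\max}/2,\dots,\theta_{\min}$:
>    - (i) Set $y_e=\min\{\theta,c_e-x_e\}$ on $S$ and $y_e=0$ elsewhere. Compute $\mathcal B$ by Lemma 2.3. Add $y_e$ to $x_e$ on every unblocked edge.
>    - (ii) Remove the saturated edges from $S$. Let $R$ be the set of unblocked edges still in $S$.
>    - (iii) If $|R|>a/(2h)$, return to (i). Otherwise remove $R$ from $S$ and move to the next scale.
> 3. Record the sets of the last list $\mathcal B$.

Assume that (c) holds in every call. Then $x\le c$ stays sparse, and slacks only decrease.

*Number of passes.* At the end of each scale, all of $S$ is blocked. So the final $S$ is settled by Step 3. Step (iii) discards at most $a/2$ edges in total, and every other edge that leaves $S$ is saturated. Each pass therefore halves the number of unsettled edges, and there are at most $1+\log_2m\le m$ passes.

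*Number of calls.* At the first scale every unblocked edge of $S$ becomes saturated, so there is one call. Consider a later scale $\theta$, and let $\mathcal B'$ be the last list of scale $2\theta$. Its union contains $S$. By (a) and (b),
$$\sum_{F\in\mathcal B'}\sigma_x(F)\le 2C\Lambda\theta a .$$
This bounds all future increase of $x$ on $S$. In a call that gets repeated, more than $a/(2h)$ edges of $S$ each gain the full amount $\theta$. Hence the scale uses at most $4C\Lambda h+1$ calls. Altogether there are $\widetilde O(1/\gamma^2)$ calls, of total cost $\widetilde O(p/\gamma^3)$.

*Optimality.* The sets recorded in one pass have total slack at most $C\Lambda\theta_{\min}m<1/m$. So all recorded sets together have slack below $1$. Merge recorded sets that share an edge until they are disjoint. By (1) and sparsity, this does not increase the total slack.

We obtain a cover $F_1,\dots,F_q$ with a saturated remainder. Its value is
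$$x(E)+\sum_i\sigma_x(F_i)<\mathrm{rank}+1.$$
The value and the rank are integers, so the cover is optimal. ∎

*Proof of Corollary 1.2.* Take $k_v=2$, $\ell=3$, and $c_e=1$, so that $\gamma=1/2$. The graph is rigid exactly when the rank is $2n-3$. Theorem 1.1 gives a minimum-cost basis if each weight is a large constant minus the cost. For the other claims, let $N=m+1$.

An edge is *redundant* if some basis avoids it. Compute an optimal cover for $k_v=2N$, $\ell=3N$, $c_e=N-1$. It is an optimal cover of the original instance whose remainder is as large as possible. The remainder of any optimal cover lies in every basis. Conversely, an optimal cover of the redundant edges is an optimal cover of $E$, and its remainder contains all nonredundant edges. So the computed remainder is exactly the set of nonredundant edges.

For $n\ge4$, a graph is globally rigid exactly when it is rigid, 3-connected, and all its edges are redundant [Hen92, Con05, JJ05]. Testing 3-connectivity takes linear time [HT73].

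Finally, compute an optimal cover for $k_v=2N$, $\ell=3N-1$, $c_e=2N$. Here $\gamma\ge1/2$. The remainder is empty, because a single edge costs only $N+1$ as a set. So the cover is an optimal cover of the original instance that partitions $E$ into as few sets as possible.

Each set of an optimal partition is tight for a basis, and hence rigid. The partition therefore refines the partition of $E$ into rigid components. The sets inside a component $Q$ have total value at least the rank of $Q$, which is $b(Q)$. So the rigid components also form an optimal partition, and they are the one we computed. ∎

## 3 Implementing the Filter

Sparsity imposes no constraint on the empty set. This prevents us from finding overfull sets with one minimum cut, since $k(V(F))-x(F)$ is minimized by $F=\emptyset$ when $x$ is sparse. We therefore charge for a few vertices in advance.

A *probe* is a pair $(Z,P)$ with $Z\subseteq P\subseteq V$. The vertices of $Z$ are its *pins*, and $P$ is its *region*. Let $E[P]$ be the set of edges contained in $P$. The next lemma is proved in Section 4.

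**Lemma 3.1** (Probes). *Given a sparse $x$, we can sample a list of probes in which each vertex lies in at most $\Lambda=\widetilde O(1/\gamma)$ regions. For each fixed nonempty $F\subseteq E$, with high probability some probe satisfies*
$$Z\subseteq V(F)\subseteq P\qquad\text{and}\qquad k(Z)\ge\ell-\frac4\gamma\,\sigma_x(F).\tag{2}$$
*The total size of the flow instances and the further time are $\widetilde O(p/\gamma)$.*

> **Algorithm 2: The filter**
>
> 1. Sample probes for $x$ by Lemma 3.1.
> 2. For each probe $(Z,P)$, find a set $F^*\subseteq E[P]$ minimizing
> $$g(F)=k(Z\cup V(F))-x(F)-C\,y(F).$$
> 3. Put $F^*$ in $\mathcal B$ if it is nonempty and $g(F^*)<\ell$.

Step 2 is one minimum cut per probe. Join the source to each $e\in E[P]$ with capacity $x_e+Cy_e$. Join $e$ to its vertices with infinite capacity. Join each $v\in P\setminus Z$ to the sink with capacity $k_v$. The best cut with $F$ as its source-side edges has value $g(F)$ plus a constant.

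The bound on the regions gives both the claimed cost and (b). Property (a) holds because
$$\sigma_x(F^*)\le g(F^*)-\ell+C\,y(F^*)<C\,y(F^*).$$

For (c), there may be exponentially many overfull sets. We show that it is enough to block at most $m$ of them, chosen independently of the probes.

Let $z=x+y$. Among all families of disjoint nonempty edge sets, choose one minimizing the sum of the slacks $\sigma_z$. Subject to this, make its union as small as possible. Call its members *cores*. Dropping a core, or replacing it by a subset, shows that every core $K$ satisfies
$$\sigma_z(K)<0,\qquad \sigma_z(K')>\sigma_z(K)\quad\text{for }\emptyset\ne K'\subsetneq K.\tag{3}$$

**Claim 3.2.** *The vector $z'$ that equals $x$ on the cores and $z$ elsewhere is sparse.*

*Proof.* Let $F$ be nonempty. Let $K_1,\dots,K_j$ be the cores that meet $F$, where possibly $j=0$. Put $F^+=F\cup K_1\cup\dots\cup K_j$.

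Replacing these cores by $F^+$ cannot improve the family, so $\sigma_z(F^+)\ge\sum_i\sigma_z(K_i)$. Adding $\sum_iy(K_i)$ to both sides gives
$$\sigma_{z'}(F^+)\ge\sum_i\sigma_x(K_i).$$
Now add the cores to $F$ one at a time and apply (1). Each intersection $F\cap K_i$ has nonnegative slack, because $z'=x$ there. Hence
$$\sigma_{z'}(F^+)\le\sigma_{z'}(F)+\sum_i\sigma_x(K_i).$$
Together these give $\sigma_{z'}(F)\ge0$. ∎

**Claim 3.3.** *If some probe satisfies (2) for a core $K$, then all of $K$ is blocked.*

*Proof.* Let $t=\sigma_x(K)\ge0$. By (3), $y(K)>t$. For this probe, $K\subseteq E[P]$ and
$$g(K)=\ell+t-C\,y(K)<\ell-(C-1)t\le k(Z)=g(\emptyset).$$
In particular $g(K)<\ell$. For nonempty $K'\subsetneq K$, (3) gives
$$g(K')\ge\ell+\sigma_z(K')-(C-1)y(K')>\ell+\sigma_z(K)-(C-1)y(K)=g(K).$$
So $K$ is the unique minimizer of $g$ among its subsets. Since $g$ is submodular and $F^*$ minimizes it,
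$$g(F^*\cap K)\le g(K)+g(F^*)-g(F^*\cup K)\le g(K).$$
Thus $K\subseteq F^*$. Also $g(F^*)\le g(K)<\ell$, so $F^*\in\mathcal B$. ∎

By Lemma 3.1 and a union bound, all cores are blocked with high probability. The vector in (c) is then at most $z'$, so it is sparse by Claim 3.2. This proves Lemma 2.3.

## 4 Probe Sampling Subroutine

We first obtain one pin from a random arborescence. One pin suffices when $\ell\le\kappa$. For larger $\ell$, we delete that pin and repeat the construction inside its region.

Centroids of a tree are used to locate directed cuts in [CLN+21], and to recognize sparse graphs in [DM26]. Our trees come from the following result. An *$r$-arborescence* is a spanning tree directed away from the root $r$.

**Theorem 4.1** (Marginal Contraction, [FLSW26, Section 2]). *Let $T$ be an $r$-arborescence in a digraph with $M$ arcs. Let $q$ be coordinatewise at least some convex combination of indicator vectors of $r$-arborescences. One can sample an $r$-arborescence $T'$ with $\mathbb E[\mathbf 1_{T'}\mid T]\le(\mathbf 1_T+q)/2$. This takes one maximum flow of size $\widetilde O(M)$ and $\widetilde O(M)$ further time.*

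### 4.1 Finding One Pin

In the next lemma, edges may have a single vertex, and vertices may be isolated. The size of a hypergraph counts its vertices and incidences.

**Lemma 4.2.** *Let $\lambda>0$ and $0<\varepsilon\le1$. Consider a hypergraph of size $s$ with $k_v\ge\lambda$ for all $v$, and a vector $x\ge0$ with $k(V(F))-x(F)\ge\lambda$ for all nonempty $F$.*

*We can sample pairs $(u,P)$ with $u\in P$ such that each vertex lies in $\widetilde O(1/\varepsilon)$ of the sets $P$. For each fixed nonempty $F$ with*
$$k(V(F))-x(F)\le(2-\varepsilon)\lambda,$$
*with high probability some pair has $u\in V(F)\subseteq P$. The total flow size and the further time are $\widetilde O(s/\varepsilon)$.*

*Proof.* Split each $x_e$ into amounts $a_{e,v}\ge0$ for $v\in e$, so that $\sum_ea_{e,v}\le k_v$ at every vertex. Hall's condition for this is $x(F)\le k(V(F))$, so one maximum flow finds such a split.

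Build a digraph on $\{r\}\cup V\cup E$ with the following arcs:

- $r\to v$ of weight $k_v-\sum_ea_{e,v}$, for each vertex $v$;
- $e\to v$ of weight $a_{e,v}$, for each $v\in e$;
- $v\to e$ of weight $\lambda$, for each $v\in e$.

Consider a nonempty node set $X\cup F$ with $X\subseteq V$ and $F\subseteq E$. If $V(F)\not\subseteq X$, an arc of weight $\lambda$ enters it. Otherwise the entering weight is exactly $k(X)-x(F)$. By the two hypotheses, this is at least $\lambda$ whether or not $F$ is empty.

All rooted cuts therefore have weight at least $\lambda$. Scale the weights to integers and apply Edmonds' theorem that the maximum number of arc-disjoint $r$-arborescences equals the minimum rooted cut [Edm73]. It shows that the weight vector divided by $\lambda$ is a valid $q$ for Theorem 4.1.

Start from any arborescence and apply Theorem 4.1 repeatedly, $j=\lceil\log_2(2\nu/\varepsilon)\rceil$ times, where $\nu$ is the number of nodes. Call the result $T$. For $F$ as in the statement, the expected number of arcs of $T$ entering $V(F)\cup F$ is at most
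$$(2-\varepsilon)+2^{-j}\nu\le2-\varepsilon/2.$$
This number is a positive integer, so it equals $1$ with probability at least $\varepsilon/2$. In that event, $V(F)\cup F$ is connected in $T$.

Contract each node $e\in E$ into its parent, which is a vertex of $e$, and delete $r$. This leaves a forest on $V$. In the event above, $V(F)$ is connected in this forest.

Take a centroid decomposition of the forest. That is, for each component $P$, output $(u,P)$ where $u$ is a centroid, delete $u$, and recurse. Each vertex lies in $O(\log p)$ pieces. If $V(F)$ is connected, then the smallest piece containing $V(F)$ has its centroid in $V(F)$.

Output the pairs from $O(\varepsilon^{-1}\log p)$ independent repetitions. ∎

### 4.2 Finding the Second Pin

*Proof of Lemma 3.1.* Let $\lambda=\min\{\ell,\kappa\}$, so that $\ell=(2-\gamma)\lambda$. We output three kinds of probes.

1. Output $(\emptyset,V)$. If $\ell=0$, this probe always satisfies (2), and we stop.
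2. Apply Lemma 4.2 to $H$ with parameters $\lambda$ and $\varepsilon=\gamma/2$. Output $(\{u\},P)$ for each pair $(u,P)$.
3. For each such pair with $k_u<\ell$, form the hypergraph on $P\setminus\{u\}$ with edges $e\setminus\{u\}$ for $e\in E[P]$. Apply Lemma 4.2 to it with $\lambda'=\ell-k_u$ and $\varepsilon=1/2$. Output $(\{u,u'\},P'\cup\{u\})$ for each resulting pair $(u',P')$.

The hypotheses of Lemma 4.2 hold in Step 3. The edges are nonempty because $|e|\ge2$. Every budget exceeds $\lambda'$ because $\ell<2\kappa$. Deleting $u$ lowers $k(V(F))-x(F)$ by at most $k_u$, so this quantity stays at least $\lambda'$.

Step 3 multiplies the overlap and the cost of Step 2 by a polylogarithmic factor. This gives the stated bounds.

Now fix a nonempty $F$, and let $t=\sigma_x(F)$. If $t\ge\gamma\lambda/2$, then $4t/\gamma\ge2\lambda\ge\ell$, so $(\emptyset,V)$ satisfies (2).

Otherwise $k(V(F))-x(F)=\ell+t<(2-\gamma/2)\lambda$. With high probability, Step 2 produces a pair with $u\in V(F)\subseteq P$. If $k_u\ge\ell-2t$, then $(\{u\},P)$ satisfies (2).

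In the remaining case $\lambda'>2t$, and so
$$k(V(F)\setminus\{u\})-x(F)=\lambda'+t<\tfrac32\lambda'.$$
With high probability, Step 3 then produces a pair with $u'\in V(F)\setminus\{u\}\subseteq P'$. The resulting probe has $k(Z)\ge2\kappa>\ell$, so it satisfies (2). ∎

## 5 Recovering a Weighted Integral Solution

It remains to prove Lemma 2.2. We simulate the greedy algorithm by divide and conquer on the edge order. To keep the subproblems small, we replace tight sets by single hyperedges.

### 5.1 Tight Sets are Interchangeable

**Lemma 5.1.** *Let $x$ be a sparse vector on a nonempty edge set $F$, with $x(F)=b(F)$. Let $x'\ge0$ be a vector on a disjoint edge set $E'$. The combined vector is sparse if and only if $x'$ is sparse and*
$$x'(F')\le k(V(F')\setminus V(F))\qquad\text{for all }F'\subseteq E'.$$

*Proof.* The displayed inequality is the constraint of $F\cup F'$, so both conditions are necessary. Conversely, for nonempty $F_0\subseteq F$ and any $F'\subseteq E'$, they give
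$$x(F_0)+x'(F')\le k(V(F_0))-\ell+k(V(F')\setminus V(F))\le b(F_0\cup F').$$
Sets contained in $E'$ are handled by the sparsity of $x'$. ∎

The conditions depend on $(F,x)$ only through $V(F)$. So we may substitute any other tight sparse vector with the same vertex set. One choice is a *body*: a single hyperedge $U=V(F)$ whose value is fixed at $k(U)-\ell$.

### 5.2 The Recursion

*Proof of Lemma 2.2.* Discard the edges of nonpositive weight, and sort the rest by decreasing weight. The greedy vector is the lexicographically largest sparse vector $x\le c$.

A subproblem has *fixed* edges and an ordered list $A$ of *active* edges. Active edges are original edges. Fixed edges are original edges or bodies, and their capacities form a sparse vector. The fixed edges come first in the order, so greedy saturates them. The task is to compute the greedy values on $A$. Initially all edges are active.

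If $|A|=1$, the answer is the rank minus the total fixed capacity. Otherwise split $A$ into a first half $A_1$ and a second half $A_2$. Compute an optimal cover $F_1,\dots,F_q$ of the fixed edges together with $A_1$. The greedy vector $x$ is maximal on this sub-hypergraph. So it is tight on each $F_i$ and saturates the remainder.

The greedy vector of $F_i$ alone is maximal on $F_i$, so it is tight as well. By Lemma 5.1, we can substitute it for $x|_{F_i}$ and keep sparsity. If the two differed, the substitution would increase $x$ lexicographically. Hence they are equal.

We can therefore recurse on the following subproblems:

- each $F_i$ that contains an active edge, on its own;
- one subproblem with active edges $A_2$, whose fixed edges are the remainder and one body on each $V(F_i)$.

The last subproblem has the correct greedy values by Lemma 5.1. The depth of the recursion is $O(\log m)$.

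*Number of edges.* Each edge of a subproblem passes to at most one child. So each original edge occurs at most once per depth. If $F_i$ has no active edge, its body replaces at least one edge that passes to no child. Otherwise, charge its body to an active edge of $F_i$. The total number of edges thus grows by at most $m$ per depth, and is always $O(m\log m)$.

*Size.* Before solving a subproblem, trim its bodies. While a body has at least three vertices and one of them, $v$, lies in no other edge, delete $v$ and lower the body's value by $k_v$. This changes no slack. Its cost is linear in the size of the subproblem before trimming, and these sizes sum to at most twice the parent's size.

Suppose a trimmed subproblem has $\beta\ge1$ bodies, and original edges of total size $p'$. Let $d(v)$ count the bodies containing $v$. The sparsity constraint of the set of all bodies reads
$$\sum_{v:\,d(v)\ge1}k_v\,(d(v)-1)\le(\beta-1)\ell<2\kappa\beta .$$
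So vertices with $d(v)\ge2$ account for at most $4\beta$ incidences with bodies. A vertex with $d(v)=1$ lies either in an original edge or in a body of size two. These vertices account for at most $p'+2\beta$ such incidences.

The subproblem therefore has size at most $2p'+6\beta$. Summing gives $O(p+m\log m)$ per depth, and $\widetilde O(p)$ in total. ∎

## References

- [AK26] P. Arkhipov, V. Kolmogorov. A faster algorithm for the $k$-forest problem: breaking the $O_k(n^{3/2})$ complexity barrier.
- [CLN+21] R. Cen, J. Li, D. Nanongkai, D. Panigrahi, K. Quanrud, T. Saranurak. Minimum cuts in directed graphs via partial sparsification. FOCS 2021.
- [Con05] R. Connelly. Generic global rigidity. *Discrete Comput. Geom.*, 2005.
- [DM25] B. Deák, P. Madarasi. Quadratic-time algorithm for the maximum-weight $(k,\ell)$-sparse subgraph problem. Preprint, 2025.
- [DM26] B. Deák, P. Madarasi. Asymptotically faster algorithms for recognizing $(k,\ell)$-sparse graphs. arXiv:2604.13025.
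- [Edm70] J. Edmonds. Submodular functions, matroids, and certain polyhedra. In *Combinatorial Structures and Their Applications*, 1970.
- [Edm73] J. Edmonds. Edge-disjoint branchings. In *Combinatorial Algorithms*, 1973.
- [FLSW26] H. Fleischmann, J. Li, T. Saranurak, B. Wang. Directed global minimum cut in almost-linear time. arXiv:2610.10898.
- [GW92] H. Gabow, H. Westermann. Forests, frames, and games: algorithms for matroid sums and applications. *Algorithmica*, 1992.
- [Hen92] B. Hendrickson. Conditions for unique graph realizations. *SIAM J. Comput.*, 1992.
- [HT73] J. Hopcroft, R. Tarjan. Dividing a graph into triconnected components. *SIAM J. Comput.*, 1973.
- [Ima85] H. Imai. On combinatorial structures of line drawings of polyhedra. *Discrete Appl. Math.*, 1985.
- [JH97] D. Jacobs, B. Hendrickson. An algorithm for two-dimensional rigidity percolation: the pebble game. *J. Comput. Phys.*, 1997.
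- [JJ05] B. Jackson, T. Jordán. Connected rigidity matroids and unique realizations of graphs. *J. Combin. Theory Ser. B*, 2005.
- [Lam70] G. Laman. On graphs and rigidity of plane skeletal structures. *J. Engrg. Math.*, 1970.
- [Lor79] M. Lorea. On matroidal families. *Discrete Math.*, 1979.
- [LS08] A. Lee, I. Streinu. Pebble game algorithms and sparse graphs. *Discrete Math.*, 2008.
- [PG27] H. Pollaczek-Geiringer. Über die Gliederung ebener Fachwerke. *ZAMM*, 1927.
- [vdB+23] J. van den Brand, L. Chen, R. Kyng, Y. P. Liu, R. Peng, M. Probst Gutenberg, S. Sachdeva, A. Sidford. A deterministic almost-linear time algorithm for minimum-cost flow. FOCS 2023.
- [Zho26] Z. Zhou. Minimum-cost $k$-arborescence packing in $\tilde O(km+k^4n)$ time. arXiv:2611.08256.
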